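\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\numberwithin{equation}{subsection}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\Aff}{\mathbb{A}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Mat}{Mat}
\DeclareMathOperator{\Fl}{Fl}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\trdeg}{tr.deg}

\begin{document}

\title[Zilber--Pink for Anderson motives]{The Zilber--Pink conjecture for families of Anderson motives}
\author{Claude}
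\date{Autonomous unpublished manuscript}
\keywords{Anderson motives, CM points, unlikely intersections, Drinfeld modular functions}
\subjclass[2020]{Primary 11G09; Secondary 11J93, 14G35}

\begin{abstract}
We prove an analogue of the Zilber--Pink conjecture for algebraic families of Anderson $t$-motives of generic characteristic. The motives may have any rank and dimension, and need not be pure or uniformizable. We show that the atypical subvarieties satisfying a separability condition are not Zariski dense. The condition is automatic when the Hodge weights are $0$ and $1$ and the characteristic exceeds the rank. We give applications to CM points and to values of the Drinfeld $j$-function. The proof rests on a quantitative Ax--Schanuel theorem, obtained by Stepanov's method.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Classical setting and motivation}
By Shimura's theory, the value of an arithmetic modular form at a CM point is an algebraic number times a power of a period. Chen and Gezmi\c{s} \cite{CG23} proved this for nearly holomorphic Drinfeld modular forms. They deduced that non-zero values at points with distinct CM fields are algebraically independent. There remain the algebraic factors. Ratios of modular forms are coordinates on modular varieties, so the polynomial relations among their CM values correspond to the subvarieties containing many CM points. More generally, one asks how often the members of a family of motives have more symmetry than a count of dimensions predicts.

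Over $\CC$, the expected answer is the conjecture of Zilber \cite{Zil02} and Pink \cite{Pin05}, which Klingler \cite{Kli17} extended to all variations of Hodge structure. It contains the Manin--Mumford and Andr\'e--Oort statements. A proof for mixed Shimura varieties has recently been announced \cite{OAI26}.

Over function fields, Andr\'e--Oort theorems were proved by Breuer \cite{Bre05} for products of Drinfeld modular curves in odd characteristic, and by Hubschmid \cite{Hub13} for points with separable reflex field on Drinfeld modular varieties. Manin--Mumford theorems are known for powers of a Drinfeld module \cite{Sca02} and for pure uniformizable Anderson modules \cite{MM26}. Beyond special points, Brownawell and Masser \cite{BM22} treated curves in the cube of the Carlitz module. Binyamini, Novikov and Saettone \cite{BNS26a,BNS26b} set up the Pila--Zannier strategy and proved Ax--Schanuel for the Drinfeld $j$-function. They name Zilber--Pink for products of Drinfeld modular curves as a further goal. Our aim is to treat arbitrary families of Anderson motives.

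\subsection{Atypical subvarieties}
Let $q$ be a power of a prime $p$, let $K=\FF_q(\theta)$, and let $\CC_\infty$ be the completed algebraic closure of $K_\infty=\FF_q((1/\theta))$. Let $L\supseteq K$ be algebraically closed. We write $f^{(i)}$ for the twist which raises coefficients to the $q^i$-th power and fixes the variable $t$. An \emph{Anderson motive} of rank $r$ and dimension $n$ is a module $M=L[t]^r$ with the operator
\[
\tau(m)=\Phi m^{(1)},\qquad \Phi\in\Mat_r(L[t]),\quad \det\Phi\in L^\times(t-\theta)^n.
\]
The exponents of the elementary divisors of $\Phi$ are its \emph{Hodge weights}. The de Rham realization $L^r$ carries a Hodge filtration $F$ and an action of the Mumford--Tate (or motivic Galois) group $G$; see \S2.2. The orbit $G\cdot F$ in the flag variety is the analogue of the period domain, and we put $d(M):=\dim G\cdot F$.

We call $M$ \emph{separable} if its semisimplification has the same Hodge weights as $M$ and has an endomorphism algebra which is separable over $\FF_q(t)$.

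Let $S$ be an irreducible variety over $\CC_\infty$ with a \emph{family} of Anderson motives, that is, a locally free $\cO_S[t]$-module with a semilinear operator $\tau$ whose geometric fibres are as above. For an irreducible closed $Z\subseteq S$, let $M_Z$ be the fibre at its geometric generic point. Put
\[
d(Z):=d(M_Z),\qquad \delta(Z):=d(Z)-\dim Z.
\]
Following \cite{Pin05,HP16,Kli17}, we call $Z$ \emph{atypical} if $\delta(Z)<\delta(S)$. We call it \emph{optimal} if $\delta(Z)<\delta(Z')$ for every irreducible closed $Z'\supsetneq Z$, and \emph{separable} if $M_Z$ is. Our main result is proved in \S6.1.

\begin{theorem}\label{T:A}
For every family of Anderson motives over $S$, the union of the separable atypical subvarieties is not Zariski dense in $S$. Moreover, $S$ has only finitely many separable optimal subvarieties.
\end{theorem}

Motives with Hodge weights in $\{0,1\}$ are the counterparts of abelian varieties and $1$-motives. They include the motives of all abelian $t$-modules on whose Lie algebra $t$ acts by $\theta$. Semisimplification does not change such weights. Also, the centre of the endomorphism algebra of a simple motive has degree at most its rank. Hence we obtain the following.

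\begin{corollary}
If the Hodge weights lie in $\{0,1\}$ and $p>r$, then the atypical subvarieties are not Zariski dense, and $S$ has only finitely many optimal subvarieties.
\end{corollary}

\begin{remark}
The theorem has two limitations. It says nothing about subvarieties which are not separable, such as points with CM by an inseparable field. These are also excluded in \cite{CG23,Hub13}. For higher Hodge weights one could ask for a finer statement, with the Hodge--Pink lattice in place of the filtration $F$. We do not prove one.
\end{remark}

\subsection{CM points and special values}
We say that a motive of rank $r$ has \emph{CM} if its endomorphism algebra contains an \'etale $\FF_q(t)$-algebra of degree $r$. Let $\Omega=\CC_\infty\setminus K_\infty$, and let $j:\Omega\to\CC_\infty$ be the Drinfeld $j$-function. For $z\in\Omega^m$, let $\kappa(z)$ be the number of $\GL_2(K)$-orbits among those $z_i$ which are not quadratic over $K$. The following is proved in \S6.2.

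\begin{theorem}\label{T:B}
\begin{itemize}
\item[(i)] If the CM points of a family are Zariski dense in $S$, then $\dim S\geq d(S)$.
\item[(ii)] Suppose that a family has rank $r$, dimension $n$, Hodge weights in $\{0,1\}$ and generic Mumford--Tate group $\GL_r$. If $\dim S<n(r-n)/2$, then the separable points whose endomorphism algebra contains a non-trivial separable field extension of $\FF_q(t)$ are not Zariski dense.
\item[(iii)] Let $S\subseteq\Aff^m_{\CC_\infty}$ be irreducible. Suppose that the coordinates of its generic point are the $j$-invariants of pairwise non-isogenous Drinfeld modules without extra endomorphisms. Then the points $(j(z_1),\dots,j(z_m))\in S$ such that $\kappa(z)<m-\dim S$, and no $z_i$ is inseparable quadratic over $K$, are not Zariski dense in $S$.
\end{itemize}
\end{theorem}

For odd $q$, part (iii) is the Zilber--Pink statement for products of Drinfeld modular curves.

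\subsection{The method}
We attach to $Z$ a variety over the $t$-line, and use its degree $\Delta$ to measure the complexity of $Z$. The formal periods along $Z$ then lie on a variety defined by equations of degree $O(\Delta)$. Theorem \ref{T:AS} converts these relations at $t=\theta$ into relations in $t$ of degree at most $\Delta^\varepsilon$. It follows that an atypical subvariety of large complexity lies in one of smaller defect or smaller complexity. No point counting, height bound or Galois orbit estimate is used.

\begin{remark}
The auxiliary polynomial with $q^i$-th power coefficients follows Stepanov and Bombieri \cite{Bom74}. Transcendence degree is detected through $p$-th powers in \cite{AMP88}, and the slow growth of solutions of Frobenius equations is exploited in \cite{ABP04}. Passing to a nearby subvariety of least dimension is the device behind the multiplicity estimates of Nesterenko and Nishioka (see \cite{Nis96}). Torsors are used as in \cite{Pap08,BCFN21}. For qualitative Ax--Schanuel theorems for Drinfeld modules, see \cite{BNS26b}, \cite{GF26} and the preprint of Todorov cited in the latter.
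\end{remark}

\subsection{Outline of the paper}
In \S2 we recall degree bounds and Mumford--Tate groups. In \S3 we construct Hodge cocharacters and describe period domains. In \S4 we study transport along formal arcs. In \S5 we prove the quantitative Ax--Schanuel theorem, and in \S6 we deduce Theorems \ref{T:A} and \ref{T:B}.

\section{Preliminaries and Background}

\subsection{Degrees}
The degree of a closed set is the sum of the degrees of its irreducible components, for a fixed embedding. We use the following facts about $\Aff^n$ over an algebraically closed field.
\begin{itemize}
\item[(D1)] We have $\deg(X\cap Y)\leq\deg X\deg Y$, linear projections do not increase degrees, and $X$ is the zero set of polynomials of degree at most $\deg X$ \cite{Hei83}. So zero sets, fibre products and images under fixed morphisms have polynomially bounded degree.
\item[(D2)] If an ideal is generated in degree at most $D$, with $D\geq3$, then it contains the $D^n$-th power of every element of its radical \cite{Kol88}.
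\item[(D3)] If $X$ is irreducible of dimension $\rho$, the polynomial functions on $X$ of degree at most $D$ form a space of dimension at most $(D+1)^\rho\deg X$ \cite{Cha89}.
\item[(D4)] A first order formula in a fixed number of variables, with polynomials of degree at most $D$, is equivalent to a quantifier free formula with polynomials of degree $D^{O(1)}$ \cite{Hei83}.
\end{itemize}

\subsection{Mumford--Tate groups}
Let $M$ be an Anderson motive over $L$. Put $\varpi=t-\theta$ and $\cO=L[[\varpi]]$. For a cocharacter $\mu$ of $\GL_r$, let $F_\mu^i$ be the sum of the weight spaces of weight at least $i$. We can write $\Phi=g\mu_0(\varpi)$ with $g\in\GL_r(\cO)$ and $\mu_0$ defined over $\cO$. The \emph{Hodge filtration} $F$ is the reduction of $F_{\mu_0}$ modulo $\varpi$. It is a point of a flag variety $\Fl$.

The letter $T$ denotes a finite dimensional representation of $\GL_r$ over $\FF_q$. Every point of $\Fl$ induces a filtration of $T$. The space $F^iT$ is the reduction of $\{v\in T\otimes\cO:\Phi v\in\varpi^iT\otimes\cO\}$.

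A subspace $W\subseteq T\otimes L(t)$ is \emph{stable} if $\Phi W=W^{(-1)}$. Stable subspaces correspond to subobjects of $T(M)$. A stable line has a generator $v\in T\otimes L[t]$ with coprime coordinates, and then $\Phi v=c\varpi^wv^{(-1)}$ with $c\in L^\times$ and $w\in\mathbb{Z}$. We call $v$ a \emph{stable vector of weight $w$}. It satisfies
\begin{equation}\label{E:hodge}
v(\theta)\in F^wT.
\end{equation}

Up to isogeny, $M$ generates an $\FF_q(t)$-linear Tannakian category \cite{Sta10}. Let $\sigma$ denote the Frobenius of $L$. There are two fibre functors over $\cO$, given by $\omega(M)=\sigma^*M\otimes\cO$ and $\omega'(M)=M\otimes\cO$, and $\tau$ is an isomorphism between them over $\cO[1/\varpi]$. Let $\cG\subseteq\GL_{r,\cO}$ be the group of tensor automorphisms of $\omega$. Its special fibre is the group $G$ of \S1.2.

\begin{theorem}[{Stalder \cite{Sta10}}]\label{T:St}
For a motive over a finitely generated field $L_0$, the Tannakian group attached to the $t$-adic Tate module is the Zariski closure of the image of Galois. Its identity component is reductive if the motive is semisimple with separable endomorphism algebra.
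\end{theorem}

A subobject over $L$ is determined by its Tate module, so it is defined over $L_0^{\mathrm{sep}}$. Hence $\cG$ is a form of this identity component. It is smooth with connected fibres, and does not change when $L$ is enlarged.

The group $\cG$ preserves every stable subspace, and it is the scheme-theoretic stabilizer of one stable line. To see the latter, use the Tate module, whose coefficient field is separable over $\FF_q(t)$. By Chevalley's theorem the group is the stabilizer of some line. This line lies in the realization of the socle of some $T(M)$, where it is the image of an equivariant projector. So the group is the stabilizer of the socle and of the graphs of finitely many of its endomorphisms, and one passes to an exterior power. We call a stable vector \emph{defining} if $\cG$ is the stabilizer of its line.

\subsection{Stable subvarieties}
Let $E$ be $\Fl$, or $\GL_r$ with the conjugation action, or a conjugacy class of cocharacters. We identify a closed subset $X$ of $E_{L(t)}$ with its closure in $\Aff^1\times E$, which is flat over $\Aff^1$. We write $X(a)$ for the fibre at $t=a$. The number $\dim X$ is the relative dimension, whereas $\deg X$ is the degree of the closure.

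We call $X$ \emph{stable} if $\Phi X=X^{(-1)}$. Equivalently,
\begin{equation}\label{E:fibres}
P\in X(a)\iff(\Phi(a)P)^{(1)}\in X(a^q)\qquad(a\neq\theta).
\end{equation}
The equations of a stable subvariety form stable subspaces, so $\cG$ preserves it. We use the same language for a pair of motives $(\Phi',\Phi)$, acting on $\GL_r$ by $Y\mapsto\Phi'Y\Phi^{-1}$. Then \eqref{E:fibres} holds wherever both matrices are invertible.

\begin{lemma}\label{L:hull}
There is a smallest stable $\cX\subseteq\Fl_{L(t)}$ with $F\in\cX(\theta)$. It is equidimensional.
\end{lemma}
\begin{proof}
The map $\varphi(a,P)=(a^{1/q},\Phi(a^{1/q})^{-1}P^{(-1)})$ is a homeomorphism from $\{a\neq\theta^q\}$ onto $\{a\neq\theta\}$. Put $p_i=\varphi^i(\theta,F)$. For large $i_0$, the closure $\cX$ of $\{p_i:i\geq i_0\}$ does not depend on $i_0$. Each of its components contains infinitely many $p_i$, hence dominates $\Aff^1$, and $\varphi$ permutes the components. So $\cX$ is stable. By \eqref{E:fibres} it contains $p_0$, and it lies in every stable subvariety containing $p_0$. By minimality its components form one $\varphi$-orbit.
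\end{proof}

We call $\cX$ the \emph{hull} of $M$.

\section{Hodge cocharacters and period domains}
In this section we show that separable motives have a Hodge cocharacter, and we use it to identify the hull.

\subsection{Split motives}
\begin{definition}
A \emph{Hodge cocharacter} of $M$ is a cocharacter $\mu$ of $\GL_{r,\cO}$ such that $F_\mu$ reduces to $F$, and $\mu$ acts with weight $w$ on every stable vector of weight $w$. We call $M$ \emph{split} if it has one.
\end{definition}

\begin{remark}\label{R:lift}
A Hodge cocharacter factors through $\cG$. To find one, it is enough to find a cocharacter over $L$ which splits $F$ and acts with the correct weight on each $v(\theta)$. Indeed, such a cocharacter lies in $G$ and lifts to $\cG$ by smoothness \cite[Exp.~XI, \S5]{SGA3}. Every such lift is a Hodge cocharacter.
\end{remark}

\begin{proposition}\label{P:split}
A separable motive is split.
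\end{proposition}
\begin{proof}
The tensor isomorphisms $\omega\to\omega'$ form a $\cG$-torsor \cite{Del90}, which has an $\cO$-point $g$ by smoothness. So $\Phi=g\gamma$ with $\gamma\in\cG(\cO[1/\varpi])$.

The group $\bar\cG$ of the semisimplification is a quotient of $\cG$, and is reductive by Theorem \ref{T:St}. By the Cartan decomposition, the image of $\gamma$ is $h\lambda(\varpi)$ with $h\in\bar\cG(\cO)$ and $\lambda$ a cocharacter over $\cO$. Changing $g$, we may assume that $h\equiv1$ modulo $\varpi$. Then the valuations of the eigenvalues of $\gamma$ are the weights of $\lambda$. These are the Hodge weights of the semisimplification, hence those of $M$. So they equal the exponents of the elementary divisors of $\gamma$.

Let $i$ be the least of them. By Hensel's lemma, $\cO^r$ is the direct sum of a part where $\varpi^{-i}\gamma$ is invertible and a part where it is topologically nilpotent. The rank of the first part is the multiplicity of $i$, so $\varpi^{i+1}$ divides $\gamma$ on the second. By induction, $\cO^r=\bigoplus V_i$ with $\varpi^{-i}\gamma$ an automorphism of $V_i$.

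Let $\mu$ have weight $i$ on $V_i$. Then $\Phi\in\GL_r(\cO)\mu(\varpi)$, so $F_\mu$ reduces to $F$. In any $T$, the weight decomposition of $\mu$ is the decomposition by valuations of eigenvalues of $\gamma$. A stable vector of weight $w$ is an eigenvector of $\gamma$ with eigenvalue of valuation $w$. Hence $\mu$ is a Hodge cocharacter.
\end{proof}

\subsection{The hull of a split motive}
Let $\mu$ be a Hodge cocharacter, and let $U\subset\GL_{r,\cO}$ be the unipotent group which lowers $\mu$-weights. The map $\nu\mapsto\nu F_\mu$ identifies $U$ with an open neighbourhood of $F$ in $\Fl_\cO$, the \emph{big cell}. Let $v$ be stable of weight $w$, and let $\nu$ be a point of $U$ over any $\cO$-algebra. The vector $\nu^{-1}v-v$ has weights less than $w$. Therefore
\begin{equation}\label{E:cell}
v\in(\nu F_\mu)^wT\iff\nu v=v.
\end{equation}
If $v$ is defining, this is equivalent to $\nu\in\cG$. By \cite[Prop.~2.1.8]{CGP15}, the group $U\cap\cG$ is smooth, and $(U\cap G)F$ is open in $G\cdot F$.

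\begin{proposition}\label{P:hull}
If $M$ is split, then over $\cO[1/\varpi]$ the hull meets the big cell exactly in $(U\cap\cG)F_\mu$. In particular $\dim\cX=d(M)$.
\end{proposition}
\begin{proof}
Let $v$ be defining, of weight $w$. The closed set $\{(a,F'):v(a)\in F'^wT\}$ contains $(\theta,F)$ by \eqref{E:hodge}, and is preserved by $\varphi$. So it contains $\cX$, and \eqref{E:cell} gives one inclusion. By flatness, the generic fibre of $\cX$ meets the big cell. Since $\cG$ preserves $\cX$, we get equality. The dimension follows from Lemma \ref{L:hull}.
\end{proof}

\section{Transport along formal arcs}
From here to the end of the proof of Theorem \ref{T:k}, we regard $\theta$ as a coordinate. Put $k=\overline{\FF}_q$. Let $S\subseteq\Aff^m_k$ be closed and irreducible, with non-constant first coordinate $\theta$. Let $\Phi\in\Mat_r(k[S][t])$ have determinant a unit times a power of $t-\theta$. We assume that the Hodge weights are constant, and that $x\mapsto F_x$ is a morphism with polynomial Pl\"ucker coordinates.

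A \emph{point} means a point $x$ over an algebraically closed field with $\theta_x\notin k$. A \emph{subvariety} means an irreducible closed $k$-subvariety on which $\theta$ is not constant. It is \emph{split} if its generic point is.

\subsection{The transport matrix}
Fix a point $x_0\in S(k_0)$, with data $\theta_0$ and $\Phi_0$. Let $\LL$ be an algebraic closure of $k_0((u))$, with $\ord u=1$. An \emph{arc} is an integral point $x\in S(\LL)$ which reduces to $x_0$ and has $\theta_x\neq\theta_0$. Finitely many elements of $\LL$ always lie in a Laurent series field over $k_0$. In this section we denote its uniformizer again by $u$.

Put $\Theta=\Phi^{(1)}$ and $B=k_0[t][(t-\theta_0^{q^i})^{-1}:i\geq1]$. As in the rigidity of local shtukas (cf.~\cite{GL11}), set
\begin{equation}\label{E:psi}
\Psi_x:=\lim_{i\to\infty}\Theta_x\Theta_x^{(1)}\cdots\Theta_x^{(i-1)}\big(\Theta_0\Theta_0^{(1)}\cdots\Theta_0^{(i-1)}\big)^{-1}\in\GL_r(B[[u]]).
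\end{equation}
The $i$-th term is congruent to $\Psi_x$ modulo $u^{q^i}$. We have $\Psi_x\equiv1$ modulo $u$, and
\begin{equation}\label{E:fe}
\Psi_x=\Theta_x\Psi_x^{(1)}\Theta_0^{-1}.
\end{equation}
Substituting $t=\theta_x$ maps $B[[u]]$ to $k_0[[u]]$. We call $y_x:=\Psi_x(\theta_x)$ the \emph{formal period matrix} of the arc.

For a subspace $W$ over $\LL(t)$, let $W(a)$ be the space of values at $t=a$ of its polynomial vectors.

\begin{lemma}\label{L:hor}
Let $T$ be a representation of $\GL_r\times\GL_r$, and let $W\subseteq T\otimes\LL(t)$ be stable for $(\Phi_x,\Phi_0)$. Let $W_0\subseteq T\otimes k_0(t)$ be its reduction modulo $u$.
\begin{itemize}
\item[(i)] $W_0$ is stable for $(\Phi_0,\Phi_0)$. If $W$ is a line and the second factor acts trivially, then $W$ and $W_0$ have the same weight.
\item[(ii)] $W=(\Psi_x,1)W_0$ over $k_0(t)((u))$, and $W(\theta_x)=(y_x,1)W_0(\theta_x)$.
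\item[(iii)] $W$ is defined over $L'(t)$, where $L'$ is the algebraic closure of $k_0(x)$.
\end{itemize}
\end{lemma}
\begin{proof}
Taking an exterior power, we may assume that $W$ is a line. Choose a generator $v$ over $k_0[[u]][t]$ whose coordinates are coprime in $\LL[t]$ and whose reduction $\bar v$ is non-zero. Then
\[
(\Theta_x,\Theta_0)v^{(1)}=c(t-\theta_x^q)^a(t-\theta_0^q)^bv,\qquad c\in k_0[[u]]^\times.
\]
Reducing, we see that $\bar v=fv_0$, where $f\in k_0[t]$ and $v_0$ is stable of some weight $w$. Moreover $f^{(1)}/f$ is a constant times $(t-\theta_0^q)^{a+b-w}$. Comparing degrees gives $w=a+b$, which proves (i). It also shows that the $q$-th power map permutes the roots of $f$. So they lie in $k$, and $\bar v(\theta_0)\neq0$.

By \eqref{E:fe}, the line $\ell$ spanned by $(\Psi_x,1)^{-1}v$ satisfies $\ell=(\Theta_0,\Theta_0)\ell^{(1)}$. It is therefore defined over $k_0(t)((u^{q^i}))$ for all $i$, hence over $k_0(t)$. So it is spanned by $\bar v$. As $\bar v(\theta_0)\neq0$, we get
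\begin{equation}\label{E:unit}
v=\lambda\cdot(\Psi_x,1)\bar v,\qquad\lambda\in k_0[[u,t-\theta_0]]^\times.
\end{equation}
This proves (ii).

Expand $\Psi_x=\sum\psi_it^i$ at $t=0$. Given $\psi_0,\dots,\psi_{i-1}$, equation \eqref{E:fe} is a polynomial system for $\psi_i$ whose Jacobian is the identity. Hence all $\psi_i$ are defined over $L'$. The ratios of the coordinates of $v$ then lie in $L'((t))\cap\LL(t)=L'(t)$.
\end{proof}

\subsection{Hodge cocharacters along arcs}
In this subsection $x_0$ is split, with Hodge cocharacter $\mu$. We view $k_0[[u]]$ as an algebra over $\cO=k_0[[t-\theta_0]]$ by $t\mapsto\theta_x$.

\begin{proposition}\label{P:open}
Every arc $x$ is split. Hence every subvariety containing a split subvariety is split.
\end{proposition}
\begin{proof}
The filtration $y_x^{-1}F_x$ reduces to $F_{x_0}$, so it equals $\nu F_\mu$ with $\nu\in U(k_0[[u]])$. Let $v$ be stable of weight $w$ for $x$, and let $v_0$ be a stable vector spanning the reduced line. By Lemma \ref{L:hor}, $v_0$ has weight $w$, and $v(\theta_x)$ is proportional to $y_xv_0(\theta_x)$. By \eqref{E:hodge} and \eqref{E:cell}, $\nu$ fixes $v_0(\theta_x)$. So the conjugate of $\mu$ by $y_x\nu$ splits $F_x$ and acts on $v(\theta_x)$ with weight $w$. Now apply Remark \ref{R:lift}.

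If a subvariety $Z'$ contains $x_0$, take a divisorial valuation on $Z'_{k_0}$ centred at $x_0$. After enlarging $k_0$, it gives an arc which is a generic point of $Z'$.
\end{proof}

A \emph{stable torsor} over $x$ is a subvariety $\cT$ of $\GL_{r,\LL(t)}$, stable for $(\Phi_x,\Phi_0)$, which is geometrically a coset $YN$ of a stable subgroup $N\subseteq\GL_{r,k_0(t)}$.

\begin{proposition}\label{P:inN}
If $N$ is the group of a stable torsor over an arc, then $\mu$ factors through $N$.
\end{proposition}
\begin{proof}
Almost all fibres of $\cT$ are non-empty. We may apply \eqref{E:fibres} at $a=\theta_0^{q^i}$ for every integer $i\neq0$. Hence $\cT(\theta_0)$ and $\cT(\theta_0^q)$ are non-empty.

Let $R$ be the valuation ring of an algebraic closure of $\LL((\varpi))$, where $\varpi=t-\theta_0$. By flatness, both $\cT$ and $\cT^{(-1)}=\Phi_x\cT\Phi_0^{-1}$ have points in $\GL_r(R)$. Also $\Phi_x\in\GL_r(R)$. Therefore
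\[
\Phi_0\in\GL_r(R)\,g\quad\text{for some }g\in N.
\]

Write $N$ as the stabilizer of a line in $T\otimes\overline{k_0(t)}$, and let $W_\chi$ be the eigenspaces of $N$. Replacing $T$ by a Frobenius twist, we may assume that they are defined over the separable closure of $k_0(t)$. Their sum $W$ is then defined over $k_0(t)$, and is stable. The weight of $\det W$ is $\sum_\chi\dim W_\chi\cdot\ord_\varpi\chi(g)$. This is therefore the sum of the weights of $\mu$ on $W$.

Since $\cG$ normalizes $N$, the cocharacter $\mu$ preserves each $W_\chi$. Let $v\in W_\chi$ be a vector of $\mu$-weight $i$ which is primitive in $T\otimes R$. Then $\Phi_0v\in\chi(g)T\otimes R$. So the reduction of $v$ lies in $F_{x_0}^bT$ for an integer $b\geq\ord_\varpi\chi(g)$, and $i\geq b$. By the previous paragraph, all these inequalities are equalities. Thus $\mu$ acts on each $W_\chi$ by scalars, and it preserves the line defining $N$.
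\end{proof}

\subsection{Arcs with bounded ramification}
The function $\theta$ might be highly inseparable on a subvariety. The next result avoids this difficulty.

\begin{proposition}\label{P:arc}
There is $m_0$, depending only on $S$ and $\Phi$, with the following property. Let $Z$ be a split subvariety with generic point $x_0\in S(k_0)$ and hull $\cX$, where $k_0$ has infinite transcendence degree. Then there are
\begin{itemize}
\item[(i)] an integer $s\geq\dim Z-1$,
\item[(ii)] an affine subspace $\Lambda\subseteq\Aff^m_{k_0}$ of codimension $s$ through $x_0$, generic over $k(x_0)$, and
\item[(iii)] an arc $x\in(S\cap\Lambda)(k_0[[u]])$,
\end{itemize}
such that $\ord(\theta_x-\theta_0)\leq m_0$ and $y_x^{-1}F_x\in\cX(\theta_x)$.
\end{proposition}
\begin{proof}
Let $R$ be the completed local ring of $S_{k_0}$ at $x_0$. Formula \eqref{E:psi} converges for the tautological point and gives $y\in\GL_r(R)$. Write $y^{-1}F=\nu F_\mu$, and let $I\subset R$ be the ideal expressing that $\nu\in\cG$. By \eqref{E:cell}, it also expresses that $yv(\theta)\in F^wT$, for a defining vector $v$. So $I$ depends on neither $\mu$ nor $v$. The number $s:=\dim R/(I,\theta-\theta_0)$ depends only on $Z$.

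\emph{Step 1: $\dim R/I=s+1\geq\dim Z$.} Let $x_1$ be any arc in $Z$. It is again a generic point of $Z$, and reduction maps $\overline{k(x_1)}$ isomorphically onto $\overline{k(x_0)}$. So $v$ is the reduction of a defining vector $v_1$ for $x_1$. By \eqref{E:unit} and \eqref{E:hodge}, $I$ vanishes at $x_1$. As $x_1$ was arbitrary, $\dim Z\leq\dim R/I\leq s+1$.

Let $I_1\subset R_1$ be the analogue of $I\subset R$ at $x_1$. Re-expansion around $x_1$ gives a map $R[[u]]\to R_1$. By \eqref{E:psi}, the transport from $x_0$ is the transport from $x_1$ multiplied by $\Psi_{x_1}$. By \eqref{E:unit}, the image of $I$ therefore generates $I_1$.

Let $I'$ be the saturation of $I$ with respect to $\theta-\theta_0$. This element is a unit in $R_1$, so $I'$ also generates $I_1$. Put $s'=\dim R/I'-1$. Choose linear forms $l_1,\dots,l_{s'}$ such that $R/(I',\theta-\theta_0,l_i(x-x_0))$ is Artinian, where $x$ denotes the coordinates. Then $R[[u]]/(I',\theta-\theta_{x_1},l_i(x-x_1))$ is finite over $k_0[[u]]$. Each coordinate satisfies a monic equation in this ring, so $R_1/(I_1,\theta-\theta_{x_1},l_i(x-x_1))$ is Artinian. Computing $s$ at $x_1$, we get $s\leq s'$, as required.

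\emph{Step 2: the bound.} Let $\Lambda$ be defined by $s$ generic linear forms $l_i(x-x_0)$. The ring $R/(I,\theta-\theta_0,l_i)$ has finite length. We claim that this length is bounded independently of $Z$.

The variety $U\cap G$ is smooth, and is preserved by the contracting action of $\mu$. So its ideal in $U$ is generated by at most $\dim U$ homogeneous polynomials whose weights are weights of coordinates. These have bounded degree. The point $x_0$, a basis diagonalizing $\mu$ modulo $\varpi$, these polynomials and the $l_i$ form a point of a fixed scheme of finite type over $k(\theta)$. The Taylor coefficients of the generators of $(I,\theta-\theta_0,l_i)$ are regular functions on that scheme. The loci where the length is at least $n$ are thus closed, and they decrease with $n$. So they stabilize, and the finite lengths have a bound $m_0$.

By Step 1, $R/(I,l_i)$ has dimension one. The normalization of a one-dimensional component gives an arc with $\ord(\theta_x-\theta_0)\leq m_0$. It satisfies the last condition by Proposition \ref{P:hull}.
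\end{proof}

\section{A quantitative Ax--Schanuel theorem}

\subsection{Statement and an approximation lemma}
\begin{theorem}\label{T:AS}
Let $m_0\geq1$ and $\varepsilon>0$, and let $\Delta$ be large in terms of $S,\Phi,m_0,\varepsilon$. Let $x\in S(k_0[[u]])$ be an arc with $\ord(\theta_x-\theta_0)\leq m_0$. Let $V\subseteq S\times\Mat_r$ be defined over $k_0$ by equations of degree at most $\Delta$, and suppose that $(x,y_x)\in V$.

Then there is $(x',y')\in V(\LL)$ reducing to $(x_0,1)$, with $x'$ an arc, and a stable torsor $\cT$ over $x'$ with group $N$, such that:
\begin{itemize}
\item[(i)] $\cT$ is defined over $\overline{k_0(x')}(t)$, and $y'\in\cT(\theta_{x'})$;
\item[(ii)] $\trdeg_{k_0}k_0(x',y')\geq\dim N+1$;
\item[(iii)] if equality holds in (ii), then $\deg N\leq\deg\cT\leq\Delta^\varepsilon$.
\end{itemize}
\end{theorem}

Suppose that there is a sequence of counterexamples with $\Delta\to\infty$. Fix a non-principal ultrafilter on its index set. For the rest of this section all objects depend on the index, and all assertions are meant for almost all indices. A quantity is \emph{moderate} if it is at most $\Delta^C$ for some constant $C$. A polynomial or variety is moderate if its degree is. An element of a valued field is \emph{negligible} if its order is not moderate; zero is negligible. We will show that the conclusion of the theorem holds, which is a contradiction.

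\begin{lemma}\label{L:approx}
Let $n$ be fixed, and let $\xi$ be an integral point of $\Aff^n$ over a valued field in which $k_0$ is trivially valued. There is a moderate irreducible $X\subseteq\Aff^n_{k_0}$ such that, for moderate polynomials $P$,
\[
P(\xi)\text{ is negligible}\iff P|_X=0.
\]
If the field is $\LL$, then $X$ has a generic point $\xi'\in\LL^n$ with $\xi'-\xi$ negligible.
\end{lemma}
\begin{proof}
Call a closed set \emph{close} if the least order at $\xi$ of an element of its ideal is not moderate. By (D2), the zero set of moderate polynomials which are negligible at $\xi$ is close. A moderate close set has a close component, as one sees from the product of the ideals of the components.

Choose a moderate, irreducible, close $X$ of least dimension. Suppose that a moderate $P$ is negligible at $\xi$ but non-zero on $X$. By (D1), $X\cap\{P=0\}$ is moderate and close. This contradicts minimality.

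For the last assertion, take a generic linear projection $\pi$ which is finite from $X$ onto $\Aff^{\dim X}$. The field $k_0((u))$ has infinite transcendence degree over $k_0$. So after a negligible change of $\xi$, the coordinates of $\pi\xi$ are algebraically independent. The points $p_i\in X$ above $\pi\xi$ are then generic.

Choose a linear form $l$ over $k_0$ with $\ord l(\xi-p_i)=\ord(\xi-p_i)$ for all $i$. The minimal polynomial of $l|_X$ over $k_0[\pi]$ is monic of degree at most $\deg X$, and gives an element of the ideal of $X$. Its value at $\xi$ is a product of at most $\deg X$ factors $l(\xi-p_i)$. So one of these is negligible.
\end{proof}

\subsection{Construction of the torsor}
Apply Lemma \ref{L:approx} to $\xi=(x,y_x)$. We get a variety $V'$ with generic point $\xi'=(x',y')$. Then $V'\subseteq V$. The point $\xi'$ reduces to $(x_0,1)$, and $\ord(\theta_{x'}-\theta_0)\leq m_0$. Write $\theta'=\theta_{x'}$.

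Apply the lemma also to $\zeta=(\xi,t,\Psi_x)$, over $k_0(t)((u))$. We get a variety $X$. The closure of its projection to the coordinates $(\xi,t)$ satisfies the same moderate equations as $V'\times\Aff^1$. By (D1) the two are equal. Let $\cT\subseteq\Aff^1\times\GL_r$ be the invertible part of the fibre of $X$ over $\xi'$. It is dense in that fibre, as $\det\Psi_x$ is a unit. It is equidimensional, and all its components dominate $\Aff^1$.

\begin{lemma}\label{L:torsor}
$\cT$ is a stable torsor satisfying Theorem \ref{T:AS}(i), and $\deg N\leq\deg\cT$.
\end{lemma}
\begin{proof}
Let $P$ be a moderate equation of $X$, so that $f=P(\zeta)\in B[[u]]$ is negligible. Then $f(\theta_x)=P(\xi,\theta_x,y_x)$ is negligible. It is the value at $\xi$ of a moderate polynomial, so $P(\xi',\theta',y')=0$. Hence $y'\in\cT(\theta')$.

Similarly, $f^{(1)}=P^{(1)}(\xi^{(1)},t,\Theta_x^{-1}\Psi_x\Theta_0)$ is negligible. Clearing denominators gives another moderate equation of $X$. Thus $\Theta_{x'}^{-1}\cT\Theta_0\subseteq\cT^{(1)}$. Both sides are equidimensional, with the same dimension and number of components. So $\cT$ is stable.

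Apply Lemma \ref{L:hor} to the space of all equations of $\cT$ up to some large degree. We find that $\cT$ is defined over $\overline{k_0(x')}(t)$, and that $\cT=\Psi_{x'}N$ for a stable closed subset $N\subseteq\GL_{r,k_0(t)}$. We also find that $y_{x'}^{-1}y'\in N(\theta')$. Reducing modulo $u$ gives $1\in N(\theta_0)$. By \eqref{E:fibres}, $1\in N(\theta_0^{1/q^i})$ for all $i\geq0$, so $1\in N$.

Since $\Psi_{x'}\equiv1$, the set $N$ lies in the reduction of $\cT$. It is equidimensional of the same dimension. So $\deg N\leq\deg\cT$, and $N$ is moderate.

It remains to show that $N$ is a group. The point $\zeta'=(\xi',t,\Psi_{x'})$ lies on $X$, and $\zeta'-\zeta$ is negligible by \eqref{E:psi}. So $\zeta'$ satisfies exactly the same moderate equations as the generic point of $X$. Consider the following property of a point $(\eta,a,Y)$:
\[
(\eta,a,Yg)\in X\quad\text{for all }g\in N(a).
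\]
It holds at $\zeta'$. By (D4) it holds at the generic point of $X$. Hence $\cT N\subseteq\cT$, that is, $NN\subseteq N$. A closed submonoid of $\GL_r$ is a subgroup.
\end{proof}

\subsection{The auxiliary polynomial}
Put $\rho=\dim V'$. Choose $Q=q^i$ with $\Delta^\varepsilon/q<Q\leq\Delta^\varepsilon$, and put $D=\lfloor Q^{1-1/(4\rho+4)}\rfloor$.

\begin{lemma}\label{L:step}
Any $\rho+1$ linear forms $l_0,\dots,l_\rho$ in $(t,Y)$ over $k_0$ satisfy on $\cT$ a non-trivial relation over $\LL$, of degree at most $D$ in each $l_j$.
\end{lemma}
\begin{proof}
\emph{Step 1: construction.} Iterating \eqref{E:fe} and putting $t=\theta_x$, we get
\[
l_j(t,\Psi_x)^{(i)}\big|_{t=\theta_x}=R_j(\xi)/b(\xi).
\]
Here $R_j$ and $b$ are polynomials over $k_0$ of degree at most $cQ$, for a constant $c$, and $b(\xi)$ is a unit.

Let $H_n$ be the space of polynomial functions of degree at most $n$ on $V'$. Put $c_1=1+(\rho+1)c$ and $n_e=D(c_1Q)^e$. By (D3), $\dim H_{n_e}\leq Q^{O(1)}(c_1Q)^{e\rho}$. So there is a bounded $e$ with
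\[
\dim H_{n_{e+1}}\leq(c_1Q)^{\rho+1/2}\dim H_{n_e}.
\]
Let $\alpha$ range over $\{0,\dots,D\}^{\rho+1}$, and consider the semilinear map
\[
\bigoplus_\alpha H_{n_e}\to H_{n_{e+1}},\qquad(c_\alpha)\mapsto\sum_\alpha c_\alpha^Q\,R^\alpha\,b^{(\rho+1)D-|\alpha|}.
\]
As $(D+1)^{\rho+1}\geq Q^{\rho+3/4}$ and $k_0$ is perfect, its kernel contains some $(c_\alpha)\neq0$. Lift the $c_\alpha$ to moderate polynomials, and put
\[
P=\sum_\alpha c_\alpha l^\alpha,\qquad f=P(\zeta)=\sum_nf_n(t)u^n\in B[[u]].
\]
Up to a unit, $f^{(i)}(\theta_x)$ is the value at $\xi$ of a moderate polynomial vanishing on $V'$. So $f^{(i)}(\theta_x)$ is negligible.

\emph{Step 2: $f$ is negligible.} Suppose that $a=\ord f$ is moderate. Modulo $u^{a+1}$, the matrix $\Psi_x$ is given by a term of \eqref{E:psi} with $O(\log\Delta)$ factors. Its entries have a common denominator in $B^\times$, and numerators and denominator have degree $O(\log\Delta)$ in $t$. So the numerator of $f_a$ has degree $O(D\log\Delta)$. Consequently
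\[
\ord f_a^{(i)}(\theta_x)=O(m_0D\log\Delta)<Q.
\]
In the sum $f^{(i)}(\theta_x)=\sum_nf_n^{(i)}(\theta_x)u^{nQ}$, the term $n=a$ thus has order less than $(a+1)Q$. All later terms have order at least $(a+1)Q$. So $f^{(i)}(\theta_x)$ has moderate order, contrary to Step 1.

Hence $P$ vanishes on $X$. The $c_\alpha(\xi')$ are not all zero, so $P(\xi',\cdot)$ is the required relation.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T:AS}]
Part (i) is in Lemma \ref{L:torsor}. The total dimension of $\cT$ is $\dim N+1$. By Lemma \ref{L:step} it is at most $\rho=\trdeg_{k_0}k_0(\xi')$, which is (ii).

Suppose that equality holds. A generic linear map to $\Aff^{\rho+1}$ sends $\cT$ birationally onto a hypersurface of degree $\deg\cT$. Lemma \ref{L:step} then gives $\deg\cT\leq(\rho+1)D\leq\Delta^\varepsilon$.
\end{proof}

\section{Atypical subvarieties and CM points}

\subsection{Proof of the main theorem}
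We keep the setting of \S4. For a subvariety $Z$, put $\delta(Z)=d(Z)-\dim Z$, with the dimension taken over $k$. Let $\Delta(Z)$ be the degree of the hull of its generic point.

\begin{proposition}\label{P:descent}
There is $\Delta_0$ such that every split subvariety $Z$ with $\Delta(Z)>\Delta_0$ lies in a split subvariety $Z^+$ satisfying
\[
\delta(Z^+)<\delta(Z),\qquad\text{or}\qquad\delta(Z^+)=\delta(Z)\ \text{ and }\ \Delta(Z^+)<\Delta(Z).
\]
\end{proposition}
\begin{proof}
Take $x_0,\cX,s,\Lambda,x$ from Proposition \ref{P:arc}, and a Hodge cocharacter $\mu$ of $x_0$. On pairs $(\eta,Y)\in S\times\GL_r$, the conditions $\eta\in\Lambda$ and $Y^{-1}F_\eta\in\cX(\theta_\eta)$ are given by equations of degree at most $c\Delta(Z)$. Here $c$ depends only on $S$ and $\Phi$. The pair $(x,y_x)$ satisfies them.

Apply Theorem \ref{T:AS}, with $\varepsilon$ to be chosen, to get $x',y',\cT,N$. Write $\theta'=\theta_{x'}$ and $\rho=\trdeg_{k_0}k_0(x',y')$. Let $Z^+$ be the closure of $x'$ over $k$. It contains $Z$, and it is split by Proposition \ref{P:open}. Since $\theta'$ is transcendental over $k_0$, the fibres $N(\theta')$ and $\cX(\theta')$ are generic fibres.

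\emph{Step 1: a dimension count.} The filtration $F':=y'^{-1}F_{x'}$ lies in $\cX(\theta')$. Let $e$ be the dimension of its orbit under $N(\theta')$. By flatness of $\cT\times_{\Aff^1}\cT$, we have $\cT(\theta')\subseteq y'N(\theta')$. So the set
\[
\{Y\in\cT(\theta'):Y^{-1}F_{x'}\in\cX(\theta')\}
\]
has dimension at most $\dim N-e+d(Z)$. It contains $y'$, and is defined over $\overline{k_0(x')}$.

Next, $x'$ is a non-constant point of $Z^+\cap\Lambda$. As $\Lambda$ is generic through $x_0$, we have $\trdeg_{k_0}k_0(x')\leq\dim Z^+-s$. Adding the two bounds and using $s\geq\dim Z-1$ gives
\begin{equation}\label{E:count}
e-\dim Z^+\leq\delta(Z)-(\rho-\dim N-1).
\end{equation}

\emph{Step 2: the hull of $Z^+$.} The filtration $F'$ reduces to $F_{x_0}$, so it lies in the big cell. By Proposition \ref{P:hull}, $F'=F_{\mu'}$ for a $\cG$-conjugate $\mu'$ of $\mu$. By Proposition \ref{P:inN}, and because $\cG$ normalizes $N$, the cocharacter $\mu'$ factors through $N(\theta')$.

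Consider the cocharacters of $N$ which are conjugate to $\mu$ in $\GL_r$. They form a closed set defined by equations of degree $O(\deg N)$. It consists of finitely many $N$-orbits, by conjugacy of maximal tori. These orbits are closed, since semisimple conjugacy classes are closed. Let $\mathcal C$ be the union of the orbits of those $\lambda$ with $\dim NF_\lambda=e$. It is a union of components, and it is stable.

Let $\mathcal Y$ be the closure of the image of
\[
\cT\times_{\Aff^1}\mathcal C\to\Aff^1\times\Fl,\qquad(a,Y,\lambda)\mapsto(a,YF_\lambda).
\]
The source is flat over $\Aff^1$. So $\mathcal Y$ is a stable subvariety for $x'$, of dimension $e$. It contains $(\theta',y'F_{\mu'})=(\theta',F_{x'})$, and therefore contains the hull of $x'$. By Proposition \ref{P:hull}, $d(Z^+)\leq e$. Now \eqref{E:count} and Theorem \ref{T:AS}(ii) give $\delta(Z^+)\leq\delta(Z)$.

\emph{Step 3: the case of equality.} If $\delta(Z^+)=\delta(Z)$, then $d(Z^+)=e$ and $\rho=\dim N+1$. The hull of $x'$ is then a union of components of $\mathcal Y$. By (D1) and Theorem \ref{T:AS}(iii),
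\[
\Delta(Z^+)\leq\deg\mathcal Y\leq(2\deg\cT)^{c'}\leq2^{c'}(c\Delta(Z))^{c'\varepsilon},
\]
where $c'$ depends only on $r$ and the Hodge weights. Take $\varepsilon=1/(2c')$ and $\Delta_0$ large.
\end{proof}

\begin{theorem}\label{T:k}
The split subvarieties $Z$ with $\delta(Z)<\delta(S)$ are not Zariski dense in $S$.
\end{theorem}
\begin{proof}
Suppose that they are dense. Then $S$ is split by Proposition \ref{P:open}. The integers $\delta$ and $\Delta$ are bounded below. So repeated use of Proposition \ref{P:descent} shows that those $Z$ with $\Delta(Z)\leq\Delta_0$ are already dense. All of them have $d(Z)<d(S)$.

Consider the set of $x$ for which some stable subvariety of degree at most $\Delta_0$, and of dimension less than $d(S)$, contains $(\theta_x,F_x)$. By (D1) and \eqref{E:fibres}, this is a constructible condition on $x$. It holds at the generic points of a dense family of subvarieties, hence at the generic point of $S$. This contradicts Proposition \ref{P:hull}.
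\end{proof}

\begin{proof}[Proof of Theorem \ref{T:A}]
Now let $S$ be a variety over $\CC_\infty$. For the first assertion we may shrink $S$. The family descends to a finitely generated field $L_0\supseteq k(\theta)$. It then spreads out to a family over a $k$-variety $\tilde S$, which after shrinking satisfies the assumptions of \S4.

For $Z\subseteq S$, let $\tilde Z$ be the closure of its image in $\tilde S$. Then $d(\tilde Z)=d(Z)$ and $\dim\tilde Z\geq\dim Z+\trdeg_kL_0$, with equality for $Z=S$. If $Z$ is atypical and separable, then $\delta(\tilde Z)<\delta(\tilde S)$, and $\tilde Z$ is split by Proposition \ref{P:split}. Theorem \ref{T:k} gives the first assertion.

An optimal $Z\neq S$ is atypical. So the separable ones lie in finitely many proper irreducible subvarieties of $S$, and they remain optimal there. The second assertion follows by induction on $\dim S$.
\end{proof}

\subsection{CM points and special values}
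\begin{proof}[Proof of Theorem \ref{T:B}]
(i) At a CM point $x$, the group $G$ centralizes an \'etale algebra of degree $r$, so it is a torus. The motive is thus semisimple with separable endomorphism algebra. As $G$ commutes with a Hodge cocharacter, $d(x)=0$. If $\dim S<d(S)$, every CM point is therefore separable and atypical, and Theorem \ref{T:A} applies.

(ii) We have $d(S)=n(r-n)$. Suppose that a separable field of degree $h\geq2$ acts at $x$. It decomposes the de Rham realization into $h$ spaces of dimension $r/h$, compatibly with $G$ and $F$. If $F^1$ meets them in dimensions $n_1,\dots,n_h$, then
\[
d(x)\leq\sum_in_i\Big(\frac rh-n_i\Big)\leq\frac{n(r-n)}h<d(S)-\dim S.
\]
So $x$ is atypical.

(iii) On the open set where no coordinate $j_i$ vanishes, take the sum of the motives of the Drinfeld modules $\theta+\tau+j_i^{-1}\tau^2$. The points in the statement are separable. At such a point, $G$ commutes with all isogenies between the factors, and fixes the Hodge line of each CM factor. So $d\leq\kappa(z)$. It remains to show that $d(S)=m$.

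At the generic point, $G$ is reductive. The planes $V_1,\dots,V_m$ are irreducible and pairwise non-isomorphic representations. They have the same determinant, namely the Carlitz motive. Let $H$ be a maximal torus of $G$ containing the reduction of a Hodge cocharacter. Let $a_i$ and $b_i$ be its characters on $F^1V_i$ and $V_i/F^1V_i$.

The sums $a_i+b_i$ are all equal, and an irreducible representation is determined by its weights. So the characters $b_i-a_i$ are distinct. The group $U\cap G$ is an $H$-stable linear subspace of $\mathbb{G}_a^m$, where $H$ acts through these characters. Hence it is a sum of coordinate lines. Each line occurs, since otherwise $G$ would fix some $F^1V_i$. Therefore $d(S)=m$.
\end{proof}

\end{document}
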